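\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\calH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}

\title{Conformal Invariance of Parafermions For Critical $\Z_N$ Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Fateev--Zamolodchikov models continue the critical Ising and three-state Potts models on isoradial graphs to any number $N$ of states. Their parafermionic observables satisfy half of the discrete Cauchy--Riemann equations. We show that the star-triangle relation supplies the other half in the scaling limit. For every $N$, all full-plane parafermion correlations converge to holomorphic, M\"obius covariant functions with the predicted weight $1-1/N$. The limit is non-trivial and is the same on a family of isoradial square lattices. As a consequence, the models have no spontaneous magnetisation, and their spin correlations decay at most polynomially fast.
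\end{abstract}

\section{Introduction}

\subsection{Motivation}

A critical planar model is expected to forget its lattice at large scales and to become conformally invariant. The star-triangle transformation has been the main tool for the first half of this prediction. For the random-cluster model with $q\in[1,4]$, it gave rotational invariance in \cite{DKKMO}, and Hansen and Manolescu \cite{HM} used it to prove universality on bi-periodic isoradial graphs. The second half has now followed for these models and their relatives \cite{DKLM,ADHLM1,ADHLM2,OA1,OA2}.

These results concern models with a positively associated percolation representation or a Gaussian height function. The limits have central charge at most $1$, and the Potts model leaves this class once it has more than four states.

There is, however, an isoradial spin model which should be critical for every number $N$ of states. It was found by Fateev and Zamolodchikov \cite{FZ}. It is the Ising model for $N=2$, the Potts model for $N=3$, and a point of the Ashkin--Teller line for $N=4$. Its conjectured limit is the parafermionic field theory of \cite{ZF}, which is generated by holomorphic fields of weight $1-1/N$. The central charge is $2(N-1)/(N+2)$, which exceeds $1$ for $N\ge5$. For these $N$ we know of no crossing estimates and of no convergence result for any observable.

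Rajabpour and Cardy \cite{RC} observed that products of order and disorder variables in this model have vanishing discrete contour integrals. This gives one equation for every two unknowns. The same shortage affects most discretely holomorphic observables \cite{Cardy}, the Ising model being the classical exception \cite{Smirnov,CS}. We give a mechanism which produces the missing equations.

\subsection{Main Result}

Fix $N\ge2$ and write
\[
\omega=e^{2\pi i/N},\qquad \rho=e^{i\pi/N},\qquad a=1/N,\qquad h=1-a.
\]
Spins are $N$-th roots of unity. For $\varphi\in(0,\pi)$, define positive weights, which satisfy $W_\varphi(\bar x)=W_\varphi(x)$, by $W_\varphi(1)=1$ and
\begin{equation}\label{eq:W}
\frac{W_\varphi(\omega^{n+1})}{W_\varphi(\omega^n)}
=\frac{\sin\big(((2n+1)\pi-\varphi)/2N\big)}{\sin\big(((2n+1)\pi+\varphi)/2N\big)} .
\end{equation}
The vertices of a rhombic tiling are alternately primal and dual. The \textbf{Fateev--Zamolodchikov model} has a spin $\sigma_v$ at each primal vertex. A rhombus with primal corners $v,v'$ and angle $\varphi$ at these corners contributes the weight $W_\varphi(\sigma_v\bar\sigma_{v'})$ of the primal edge $vv'$.

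We consider tilings by horizontal rows, the $k$-th row being made of rhombi with sides $1$ and $e^{i\theta_k}$, where $\theta_k\in(0,\pi)$. Vertices are indexed by $(j,k)\in\Z^2$ and are primal if $j+k$ is even. We call a vertex \textbf{even} if $j$ and $k$ are both even. The tiling is \textbf{admissible} if $\theta_{2k}=\theta_{2k+1}$ for all $k$, and $\theta_k=\pi/2$ for all but finitely many $k$. The choice $\theta_k\equiv\pi/2$ is the homogeneous model on the square lattice. We write $\langle\cdot\rangle$ for the infinite-volume limit with \textbf{wired} boundary conditions, meaning that all boundary spins equal $1$.

Let $\gamma$ be an oriented simple path along sides of rhombi. Give its dual vertices charges $m_f$ with $\sum m_f\equiv0\pmod N$. For a primal vertex $v$ of $\gamma$, let $n_v$ be the sum of the charges that come after $v$. The \textbf{disorder variable} $\prod\mu_f^{m_f}$ is the factor by which the weight of a configuration changes under the following rule:
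\begin{equation}\label{eq:rule}
\text{the primal edges at $v$ on the left of $\gamma$ use $\omega^{-n_v}\sigma_v$ in place of $\sigma_v$.}
\end{equation}
The modified edges form the \textbf{seam}. For an even vertex $v$, the \textbf{parafermions} are
\[
\psi^+(v)=\mu_{v+1}(\sigma_v-\rho\,\sigma_{v+2}),\qquad
\psi^-(v)=\bar\omega\,\mu_{v+1}^{-1}(\bar\sigma_v-\rho\,\bar\sigma_{v+2}).
\]
Correlations of parafermions at increasing heights are defined using a path which never goes down and which runs through each $v,v+1,v+2$ in this order. They do not depend on the choice of such a path.

\begin{thm}\label{thm:main}
Let $N\ge2$, and let $\eps_1,\dots,\eps_n\in\{\pm1\}$ have sum divisible by $N$. There is a holomorphic function $S_\eps$ on $\{\im z_1<\dots<\im z_n\}$ with the following property. For each $\delta>0$, take an admissible tiling, with angles bounded away from $0$ and $\pi$ uniformly in $\delta$, and even vertices $v_j$ such that $\frac\delta2v_j\to z_j$. Then
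\begin{equation}\label{eq:main}
\lim_{\delta\to0}\ \delta^{-nh}\big\langle\psi^{\eps_1}(v_1)\cdots\psi^{\eps_n}(v_n)\big\rangle=S_\eps(z_1,\dots,z_n).
\end{equation}
Moreover:
\begin{itemize}
\item[(i)] $S_{-+}(z_1,z_2)=C\,(-i(z_2-z_1))^{-2h}$ for some $C=C(N)>0$.
\item[(ii)] $S_\eps$ is a polynomial times $\prod_{i<j}(z_j-z_i)^{\kappa_{ij}}$, where $\kappa_{ij}=-2/N$ if $\eps_i=\eps_j$ and $\kappa_{ij}=-2h$ otherwise.
\item[(iii)] For every M\"obius map $g$, with branches continued from the identity,
\[
S_\eps(z_1,\dots,z_n)=\prod_j g'(z_j)^h\,S_\eps(g(z_1),\dots,g(z_n)).
\]
\end{itemize}
\end{thm}

The weight and the exponents $\kappa_{ij}$ are those predicted in \cite{ZF}. The theorem also shows that the spin model is critical.

\begin{cor}\label{cor:spin}
For every $N\ge2$, the homogeneous wired model satisfies $\langle\sigma_0^k\rangle=0$ for all $k\not\equiv0\pmod N$. Its two-point function tends to $0$, and $\langle\sigma_0\bar\sigma_x\rangle\ge c|x|^{-2+2/N}$ for some $c>0$.
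\end{cor}

We fall short of the full conjecture in three respects. We do not obtain the scaling limit of the spin field. We do not compute the polynomial in (ii) in general, and hence not the central charge. Finally, we treat neither domains with boundary nor isoradial graphs other than those above.

The proof has three steps. The star-triangle relation makes correlations along a path exactly invariant under rotation of all rhombus angles. Rotations by imaginary angles are then unitary, and they act on the lattice Hilbert space as exact dilations. Lastly, the known half of the Cauchy--Riemann equations writes the parafermion as a commutator with the transfer matrix. A Cauchy estimate in the spectral parameter shows that one Laurent coefficient of this commutator dominates, and this coefficient is a holomorphic field.

Several ingredients are classical. The invariance under changes of the tiling is due to Baxter \cite{Baxter}, and the interpretation of his corner transfer matrix as a boost to Thacker \cite{Thacker}. Our use of it resembles Borchers' theorem \cite{Borchers}. Proposition~\ref{prop:outer} plays the role of the statement on extensions in \cite{HM}. Reflection positivity and transfer-matrix spectra are also central in \cite{DKLM,ADHLM1}, and they give isotropy of two-point functions without integrability in \cite{Qiu}.

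\subsubsection*{Structure of the Paper}
Section~\ref{sec:background} collects the consequences of the star-triangle relation. Section~\ref{sec:boost} constructs the dilations. Section~\ref{sec:proof} proves the main estimate and deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:spin}.

\section{Background}\label{sec:background}

\subsection{The Weights}

The weights \eqref{eq:W} satisfy the star-triangle relation \cite{FZ}: flipping a hexagon of three rhombi multiplies its partition function by a constant which does not depend on the spins on its boundary. In particular, the transfer matrices of double rows on a cylinder commute.

\begin{lemma}\label{lem:J}
We have $\log W_\varphi(x)=\mathrm{const}+\sum_{k=1}^{N-1}J_k(\varphi)x^k$, where
\[
J_k(\varphi)=\frac1{2N\sin(\pi k/N)}\int_0^\varphi\frac{\cos((1-2k/N)t/2)}{\cos(t/2)}\,dt .
\]
Each $J_k$ is positive and convex on $(0,\pi)$.
\end{lemma}

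\begin{proof}
Differentiate the logarithm of \eqref{eq:W} in $\varphi$ and take the Fourier transform in $n$, using
\[
\sum_{n=0}^{N-1}\omega^{-kn}\cot(y+\pi n/N)=\frac{Ne^{i(2k-N)y}}{\sin Ny}\qquad(0<k<N)
\]
at $y=(\pi\pm\varphi)/2N$. This gives $J_k'$, and $W_0\equiv1$. The integrand is positive and increasing.
\end{proof}

Thus Ginibre's inequality \cite{Ginibre} applies: the expectation of a character $\prod\sigma_v^{k_v}$ is increasing in each coupling $J_k$. Wired expectations of characters therefore decrease as the domain grows, and the infinite-volume limit exists.

The Fourier coefficients of $W_\varphi$ are positive. When every weight is expanded in characters, a seam only multiplies each term by a phase. Hence
\begin{equation}\label{eq:bound}
\Big|\Big\langle\prod\sigma_v^{k_v}\prod\mu_f^{m_f}\Big\rangle\Big|\le\Big\langle\prod\sigma_v^{k_v}\Big\rangle\le1 .
\end{equation}

\subsection{Extensions of Isoradial Domains}

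An infinite strip with finitely many rows has a positive transfer matrix in the horizontal direction. By the Perron--Frobenius theorem, local expectations forget the conditions at its two ends.

\begin{prop}\label{prop:outer}
Fix a band of consecutive rows and a function of finitely many spins in it. Add finite stacks of rows with arbitrary angles above and below the band, and wire the two boundary lines. The expectation of the function does not depend on the order of the rows in each stack. Along the directed set of stacks, it converges to the wired expectation in the tiling which completes the band by rows of angle $\pi/2$.
\end{prop}

\begin{proof}
Two adjacent rows of a stack are exchanged by inserting a rhombus far to the left and sliding it far to the right by flips. This proves the first claim.

It remains to consider characters. Their expectations decrease when a row is added, so the limit is an infimum. A row of angle $\theta$ next to the wired line acts on the following line as an external field with couplings $J_k(\theta)+J_k(\pi-\theta)\ge2J_k(\pi/2)$. Any row of a stack may be moved to this position, and replacing it there by a row of angle $\pi/2$ lowers the expectation. The infimum is therefore approached by stacks of angle $\pi/2$.
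\end{proof}

In particular, rows lying above or below all insertions may be added or removed freely.

\subsection{Words and Their Symmetries}

A \textbf{word} is a product of letters $\Sigma$, $\Sigma^*$ and $D_m(\zeta)$, where $m\in\Z_N$ and $\zeta=e^{i\theta}$ with $\theta\in[0,\pi]$. Read from left to right, it describes a path from a primal vertex. The letter $D_m(\zeta)$ makes two steps $\zeta$ and puts charge $m$ on the dual vertex between them. The letters $\Sigma$ and $\Sigma^*$ insert $\sigma$ and $\bar\sigma$ at the current vertex. A word is \textbf{interior} if all its angles lie in $(0,\pi)$.

Let $\Phi(w)$ be the corresponding expectation, in an admissible tiling whose rows are crossed by the non-horizontal steps of $w$. We put $\Phi(w)=0$ if the total charge is non-zero.

To allow the path to backtrack along a horizontal line, we express the letters by transfer matrices. They act on functions $\Psi(\sigma,n)$ of the spins on a line and of the charge $n\in\Z_N$ which crosses that line at the origin. For interior $\zeta$, $D_m(\zeta)$ is the transfer matrix of two rows, modified by \eqref{eq:rule}. The letter $\Sigma$ is multiplication by $\sigma_0$. For horizontal steps, \eqref{eq:rule} gives the unitary operators
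\begin{equation}\label{eq:hor}
(D_m(1)\Psi)(\sigma,n)=\Psi\big((\sigma'_{v+2})_v,\,n-m\big),\qquad D_m(-1)=D_{-m}(1)^*,
\end{equation}
where $\sigma'$ is $\sigma$ with $\sigma_0$ replaced by $\omega^{-n}\sigma_0$. These formulas define $\Phi$ on all words, as a limit of normalised matrix elements on wired cylinders. We have $|\Phi|\le1$ by \eqref{eq:bound}.

Set
\[
T(\zeta)=D_0(\zeta),\qquad B(\zeta)=\zeta^{a}\big(\Sigma D_1(\zeta)-\rho D_1(\zeta)\Sigma\big),\qquad U=T(1),\qquad J=B(1)U^{-1}.
\]
The operators $\sigma_{2j}=U^j\Sigma U^{-j}$ and $\mu_{2j+1}=U^jD_1(1)U^{-j-1}$ are unitary. By \eqref{eq:hor}, $\sigma_v\mu_f=\omega\mu_f\sigma_v$ if $v<f$, and all other pairs commute. We have $J=\psi_0+\psi_1$, where
\begin{equation}\label{eq:anyon}
\psi_{2j}=\sigma_{2j}\mu_{2j+1},\qquad\psi_{2j+1}=-\rho\,\mu_{2j+1}\sigma_{2j+2},\qquad
\psi_j\psi_k=\omega\,\psi_k\psi_j\quad(j<k).
\end{equation}
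The operators $J$ and $J^*$ insert $\psi^+(0)$ and $\psi^-(0)$, respectively.

Write $w_t$ for the word obtained from $w$ by adding $t$ to all its angles.

\begin{prop}\label{prop:sym}
If $w$ and $w_t$ are interior, then $\Phi(w_t)=\Phi(w)$. Moreover, for interior $\zeta,\zeta'$, the identities
\begin{equation}\label{eq:cocycle}
[T(\zeta),T(\zeta')]=0,\qquad [B(\zeta),T(\zeta')]=[B(\zeta'),T(\zeta)]
\end{equation}
hold when inserted in $\Phi$ between any two interior words.
\end{prop}

\begin{proof}
\textbf{Step 1: rotations.} Let $\gamma$ be the path of $w$, and let $Z$ be the Minkowski sum of its steps. Sorting the steps by adjacent transpositions, in each of the two directions, tiles $Z$ by rhombi so that $\gamma$ is a path of the tiling.

For a finite list $S$ of unit vectors, consider the convex polygon $Z+\sum_{s\in S}[0,s]$. Tile it by adding, for each $s$ in turn, a ribbon of rhombi along the part of the boundary which faces $s$. Wire its boundary and let $\Phi_S(w)$ be the resulting expectation. Two consecutive ribbons are exchanged by sliding their common rhombus along them. Such flips do not cross $\gamma$, so they are compatible with \eqref{eq:rule}, and $\Phi_S(w)$ does not depend on the order of $S$. Once $\gamma$ is surrounded, the insertion is a fixed combination of characters. Hence $\Phi_S(w)$ converges along the directed set of all $S$. This limit is rotation invariant by construction.

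To identify it, put $M$ copies of $1$ and of $-1$ at the start of $S$. By flips on each side of $\gamma$, push these ribbons inwards until they run along $\gamma$. Apart from a bounded number of rhombi at distance $M$, we now see the rows crossed by $\gamma$, with the other elements of $S$ forming stacks above and below. Letting $M\to\infty$ and applying Proposition~\ref{prop:outer} shows that the limit is $\Phi(w)$, whichever tiling of $Z$ containing $\gamma$ was used.

\textbf{Step 2: the identities.} The two orders of $\zeta,\zeta'$ give two paths bounding a $2\times2$ block of rhombi, and $Z$ has a tiling containing both. It therefore suffices to move a path across one rhombus. If nothing is inserted at its middle vertices, this is a change of variables, which gives the first identity.

The second identity says that the sum of the parafermions on the steps of the path is unchanged. Here a step of angle $\theta$ carries $e^{ia\theta}\sigma\mu$ if it goes from primal to dual, and $-\rho e^{ia\theta}\sigma\mu$ otherwise. Let the rhombus have angle $\varphi$ at the starting vertex, and put $t=e^{ia\varphi}$.

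Suppose it starts at a primal vertex $p$ and ends at $p'$, and put $x=\sigma_p\bar\sigma_{p'}$. The right and left paths give its primal edge the weights $W_\varphi(\bar\omega x)$ and $W_\varphi(x)$. The identity becomes
\begin{equation}\label{eq:CR}
W_\varphi(\bar\omega x)(x-\rho t)=W_\varphi(x)(tx-\rho),
\end{equation}
which is \eqref{eq:W}.

Suppose it starts at a dual vertex, and let $n$ be the charge after the rhombus. Let $\sigma_R,\sigma_L$ be its two spins as seen from the right and left regions, and put $x=\omega^{-n}\sigma_R\bar\sigma_L$. The identity becomes
\[
W_{\pi-\varphi}(\bar\omega x)(tx-\omega)=\rho\,W_{\pi-\varphi}(x)(x-t),
\]
which is \eqref{eq:CR} for the angle $\pi-\varphi$.
\end{proof}

The second identity in \eqref{eq:cocycle} is the relation of Rajabpour and Cardy \cite{RC}.

\section{The Boost Lemma}\label{sec:boost}

Let $\HH$ be the upper half-plane. The goal of this section is the following.

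\begin{thm}[Boost]\label{thm:boost}
The letters act as contractions on a separable Hilbert space $\calH$ with a unit vector $\Omega$, and $\Phi(w)=\langle\Omega,w\Omega\rangle$. The families $T(\zeta)$ and $B(\zeta)$ extend holomorphically to $\HH$ and strongly continuously to $\overline\HH\setminus\{0\}$, where they satisfy \eqref{eq:cocycle}. Furthermore:
\begin{itemize}
\item[(i)] There is a unitary group $(V_r)_{r>0}$ which fixes $\Omega$, commutes with $\Sigma$, and satisfies
\[
V_rT(\zeta)V_r^{-1}=T(r\zeta),\qquad V_rB(\zeta)V_r^{-1}=r^{-a}B(r\zeta).
\]
\item[(ii)] $\|T(\zeta)\|\le1$, $\|B(\zeta)\|\le2|\zeta|^a$, $T(\zeta)\Omega=\Omega$ and $T(\zeta)^*=T(-\bar\zeta)$. For $r>0$, $T(r)$ is unitary and $T(ir)\ge0$.
\item[(iii)] In a joint spectral representation, $T(\zeta)$ is multiplication by $\lambda(\zeta)$. There is $\theta_0>0$ such that almost every function $\lambda$ is holomorphic and unimodular on $\R\setminus\{0\}$, and has all its zeros in the sector $\theta_0\le\arg\zeta\le\pi-\theta_0$.
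\end{itemize}
\end{thm}

\subsection{The Hilbert Space}

Define $w^*$ by reversing $w$ and putting $D_m(\zeta)^*=D_{-m}(-\bar\zeta)$. This is reflection in a horizontal line. The form $\langle w',w\rangle=\Phi(w'^*w)$ is positive semi-definite.

Indeed, given finitely many words, take a stack containing all their rows. On a cylinder, apply to the wired vector first the rows of the stack not used by $w$, and then $w$. Since transfer matrices commute, erasing the insertions gives the same vector for every $w$. The normalised Gram matrix of these vectors tends to $(\Phi(w'^*w))$ by Proposition~\ref{prop:outer}.

Let $\calH$ be the completion and $\Omega$ the empty word. For a letter $L$ and a finite combination $u$ of words, the Cauchy--Schwarz inequality iterates to
\[
\|Lu\|^2\le\|u\|^{2-2^{-k}}\,\|(L^*L)^{2^k}u\|^{2^{-k}}.
\]
The last norm is bounded in $k$ because $|\Phi|\le1$. So $L$ is a contraction. Proposition~\ref{prop:outer} gives $T(\zeta)\Omega=\Omega$. The two rows of $T(i)$ are mirror images of each other, so $T(i)\ge0$.

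\subsection{Thin Rows}

Let $\calH_0$ be the closed span of the vectors $F\Omega$, with $F$ a monomial in the operators $\sigma_v,\mu_f$. The next lemma is in the spirit of Araki's analyticity theorem \cite{Araki}.

\begin{lemma}\label{lem:thin}
There is $\theta_0>0$ such that, for every monomial $F$, the map $\theta\mapsto D_m(e^{i\theta})F\Omega$ on $(0,\theta_0)$ extends to a holomorphic $\calH_0$-valued function on $\{|\theta|<\theta_0\}$. Its value at $0$ is $D_m(1)F\Omega$. The analogous statement holds at $\theta=\pi$.
\end{lemma}

\begin{proof}
Consider one row of angle $\theta$, with an arbitrary word below it. Let $\gamma_n$ follow its lower line up to the vertex $n$, cross the row, and continue along the upper line. Number the vertices of $\gamma_n$ consecutively, so that $\gamma_n$ and $\gamma_{n+1}$ differ only at the vertex $n+1$. Monomials may be inserted along $\gamma_n$ as along a horizontal line, with the seam routed to the left of all insertions.

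The rhombus between $\gamma_n$ and $\gamma_{n+1}$ acts on functions of the spins of the path by
\[
R_n=W_\theta(\bar\sigma_n\sigma_{n+2})\qquad\text{or}\qquad R_n=\sum_{k\in\Z_N}W_{\pi-\theta}(\omega^k)(\mu_n\mu_{n+2}^{-1})^k,
\]
according to whether the vertex $n+1$ is dual or primal. Thus inserting $F$ along $\gamma_n$ is the same as inserting $R_nFR_n^{-1}$ along $\gamma_{n+1}$.

Measure operators by the sum of the moduli of their coefficients in the basis of monomials. By \eqref{eq:W}, $R_n$ is holomorphic near $\theta=0$ and equals $1+O(\theta)$. Conjugation by $R_n$ fixes every monomial which does not contain the generator of index $n+1$. It multiplies any other monomial by a function of the generators $n$ and $n+2$ which is $1+O(\theta)$.

Start with $n$ to the left of $F$, and let $n\to\infty$. If $F$ has length $\ell$, the terms which reach $k$ sites beyond $F$ have total size at most $(1+C|\theta|)^{\ell+2}(C|\theta|)^k$. For $|\theta|$ below a threshold independent of $F$, the conjugates therefore converge to a holomorphic series of monomials on the lower line. Expectations converge as well, by \eqref{eq:bound}. The row now lies above all insertions and may be removed.

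Apply this to the two rows of $D_m$ in turn, inserting $\mu^m$ in between. The bound above makes the double series converge after decreasing the threshold. At $\theta=0$ each row merely shifts the indices by one. The case $\theta=\pi$ is the mirror image.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:boost}}

Let $\calH_1$ be the closed span of the interior words. By Proposition~\ref{prop:sym},
\[
\langle w',w_t\rangle=\langle w'_t,w\rangle
\]
whenever the four words are interior. The function $t\mapsto\langle w,w_t\rangle=\|w_{t/2}\|^2$ is bounded and midpoint convex, hence continuous. It follows that $t\mapsto w_t$ is continuous in $\calH$. If a combination $u$ of words vanishes in $\calH$, then $\|u_{t/2}\|^2=\langle u,u_t\rangle=0$, and iterating gives $u_t=0$.

The maps $w\mapsto w_t$ thus form a symmetric local semigroup with dense domain in $\calH_1$. By the theorem of Fr\"ohlich and Klein--Landau \cite{Frohlich,KL}, such a semigroup has a self-adjoint generator: there is $K$ on $\calH_1$ with $w_t=e^{-tK}w$. Put $V_r=r^{iK}$. It fixes $\Omega$ and commutes with $\Sigma$. For $\theta\in(0,\pi)$, define
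\[
D_m(re^{i\theta})=V_rD_m(e^{i\theta})V_r^{-1}.
\]
For interior $w,w'$, the function
\[
G_\theta(z)=\langle e^{-\bar zK}w',D_m(e^{i\theta})e^{zK}w\rangle
\]
is holomorphic near the imaginary axis. For small real $t,z$ we have $G_\theta(t+z)=G_{\theta+t}(z)$, and this extends to imaginary $z$. Hence $G_\theta(z)=\langle w',D_m(e^{i(\theta+z)})w\rangle$. So $D_m$ is a holomorphic family of contractions of $\calH_1$.

By Lemma~\ref{lem:thin}, letters with angles close to $0$ or $\pi$ preserve $\calH_0$ and converge strongly on it to the horizontal letters. Therefore $\calH_0\subset\calH_1$. By analyticity, all interior letters preserve $\calH_0$. So $\calH_0=\calH_1=\calH$.

We may now define $D_m(\pm r)=V_rD_m(\pm1)V_r^{-1}$, which is a strongly continuous extension. Extend $T$ and $B$ by their defining formulas. Items (i) and (ii) follow, and \eqref{eq:cocycle} extends by analyticity and continuity.

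The $T(\zeta)$ are commuting normal operators, so they are represented by holomorphic functions $\lambda$ on $\HH$ with $|\lambda|\le1$ and $\lambda(-\bar\zeta)=\overline{\lambda(\zeta)}$. Apply Lemma~\ref{lem:thin} to the countably many monomials. The Taylor series of $T(e^{i\theta})F\Omega$ converges in almost every fibre, so almost every $\lambda$ extends to $\{|\log\zeta|<\theta_0\}$, with $|\lambda(1)|=1$. Conjugating by $V_r$ for rational $r$ extends $\lambda$ to $\{|\arg\zeta|<\theta_0\}$, with modulus $1$ on $(0,\infty)$. In this sector $\lambda(\zeta)\overline{\lambda(\bar\zeta)}=1$, so there are no zeros. Symmetry gives (iii). \qed

\subsection{Low-Energy States}

By (iii), $\lambda$ is an inner function with singular measure carried by $\{0,\infty\}$. It is thus the product of a Blaschke product and $e^{i(b\zeta-b'/\zeta)}$, with $b,b'\ge0$. It extends meromorphically to $\mathbb C\setminus\{0\}$, with $\lambda(-\zeta)=1/\lambda(\zeta)$. Define its \textbf{energy at scale} $r$ by
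\[
E(r)=br+b'/r+\sum_{z\in\HH:\,\lambda(z)=0}\min\big(r/|z|,\,|z|/r\big),
\]
counting multiplicities. We have $1-|\frac{\zeta-z}{\zeta-\bar z}|^2=\frac{4\im\zeta\,\im z}{|\zeta-\bar z|^2}$, and the zeros lie in a sector. Hence
\begin{equation}\label{eq:energy}
|\lambda(re^{i\theta})|\le e^{-cE(r)\sin\theta},\qquad E(r)\le\max(r/r',r'/r)\,E(r').
\end{equation}

Fix a small $c_0>0$. Let $\Pi(r_1,r_2)$ be the spectral projection on the set where $E\le c_0$ throughout $(r_1,r_2)$. On this set, expanding the logarithm of each factor and using $\lambda(ir)\ge0$ shows that
\begin{equation}\label{eq:annulus}
|\lambda-1|\le\tfrac12\text{ on }\{r_1<|\zeta|<r_2\},\text{ and $\log\lambda$ is holomorphic and odd there.}
\end{equation}
Write $\Pi^R=\Pi(0,R)$. Write $\Pi^R_\delta=\Pi(\delta^2/R,R)$ if $R\ge4\delta$, and $\Pi^R_\delta=1$ otherwise. These projections increase as $R$ decreases, and $\Pi_\delta^R\downarrow\Pi^R$ as $\delta\to0$. On the range of $\Pi^R$,
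\begin{equation}\label{eq:P}
\log\lambda(\zeta)=iP\zeta+O(|\zeta/R|^3),\qquad P=b+\sum_z\frac{2\im z}{|z|^2}\asymp \frac{E(R)}R .
\end{equation}
This defines a self-adjoint operator $P\ge0$ on the closure $\calH_+$ of $\bigcup_R\Pi^R\calH$. The union itself consists of the vectors whose $P$-spectrum is bounded.

\section{Conformal Invariance of the Parafermions}\label{sec:proof}

By Theorem~\ref{thm:boost}(i), conjugation by $V_\delta$ turns the rescaled parafermion into
\[
J_\delta:=\delta^{-h}V_\delta JV_\delta^{-1}=\delta^{-1}B(\delta)T(\delta)^{-1}.
\]
Write $J_\delta^+=J_\delta$ and $J_\delta^-=J_\delta^*$.

\subsection{The parafermion as a commutator}

\begin{lemma}\label{lem:average}
We have $\|\frac1n\sum_{j<n}U^jJU^{-j}\|\to0$.
\end{lemma}

\begin{proof}
Let $u_j$ be $\psi_{2j}$ or $\psi_{2j+1}$, and put $A_n=\frac1n\sum_{0\le j<n}u_j$. Suppose $\|A_n\|\not\to0$. Averaging suitable vector states over translations and taking a weak limit, we obtain a translation-invariant state $\phi$ on the algebra of the $u_j$ with $\phi(u_0)\ne0$.

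Let $A_n'$ be the translate of $A_n$ by $n$. By the mean ergodic theorem, $\phi(A_n^*A_n')$ and $\phi(A_n'A_n^*)$ converge to real numbers which are at least $|\phi(u_0)|^2$. By \eqref{eq:anyon}, their ratio is $\bar\omega\ne1$. This is a contradiction.
\end{proof}

Call a bounded operator $X$ a \textbf{potential} if $\|[T(\zeta),X]\|\le4|\zeta|^a$ for all $\zeta\in\overline\HH\setminus\{0\}$. The adjoint of a potential is a potential.

\begin{lemma}\label{lem:potential}
For any $\eta,\eta'>0$, there are potentials $X_n$ such that $[T(\eta),X_n]\to B(\eta)$ and $[T(\eta'),X_n]\to B(\eta')$ in norm.
\end{lemma}

\begin{proof}
For $g=T(\eta)$, put $X_g=-B(\eta)g^{-1}$, and similarly for $\eta'$. By \eqref{eq:cocycle},
\[
[T(\zeta),X_g]=B(\zeta)-gB(\zeta)g^{-1}\qquad\text{for all }\zeta.
\]
This identity passes to products if we set $X_{gg'}=X_g+gX_{g'}g^{-1}$. Let $X_n$ be the average of $X_g$ over $g=T(\eta)^jT(\eta')^k$ with $0\le j,k<n$. It is a potential. The average of $gB(\eta)g^{-1}$ tends to $0$ by Lemma~\ref{lem:average}, conjugated by $V_\eta$. The same holds for $\eta'$.
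\end{proof}

\subsection{The missing Cauchy--Riemann equation}

\begin{prop}\label{prop:key}
For all $R,\delta>0$,
\[
\|\Pi_\delta^RJ_\delta\Pi_\delta^R\|\le CR^{-h}.
\]
As $\delta\to0$, $\Pi^RJ_\delta\Pi^R$ converges in norm to an operator $Y^R$. Moreover, $\Pi_\delta^RJ_\delta\Pi_\delta^R$ and its adjoint converge strongly to $Y^R$ and $(Y^R)^*$.
\end{prop}

\begin{proof}
If $R<4\delta$, the bound follows from $\|J_\delta\|\le2\delta^{-h}$. Assume $R\ge4\delta$, and write $\Pi=\Pi_\delta^R$ and $r_1=\delta^2/R$. For a potential $X$, consider
\[
G(\zeta)=[\log T(\zeta),\Pi X\Pi]\quad\text{on the range of }\Pi,\qquad r_1<|\zeta|<R .
\]
By \eqref{eq:annulus}, $G$ is holomorphic and odd. The power series of the logarithm gives $\|G(\zeta)\|\le8|\zeta|^a$ in the upper half of the annulus, and hence in all of it. Cauchy's estimates on the outer and inner circles bound the Laurent coefficients:
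\[
\|G_k\|\le8R^{a-k}\quad(k\ge1),\qquad\|G_k\|\le8r_1^{a-k}\quad(k\le-1),\qquad G_k=0\quad(k\text{ even}).
\]
In particular $\|G_1\|\le8R^{-h}$. For $\eta\in[\delta,R/4]$,
\[
\|G(\eta)/\eta-G_1\|\le C\big(\eta^2R^{a-3}+r_1^{1+a}\eta^{-2}\big)\le CR^{-h}\big((\eta/R)^2+(\delta/R)^{2a}\big).
\]
The same estimates, applied to $\log\lambda$, give $\|\Pi\log T(\eta)\|\le C\eta/R$. Since
\[
\Pi[T(\eta),X]\Pi=\int_0^1T(\eta)^tG(\eta)T(\eta)^{1-t}\,dt,
\]
we obtain
\[
\big\|\eta^{-1}\Pi[T(\eta),X]\Pi-G_1\big\|\le CR^{-h}\big(\eta/R+(\delta/R)^{2a}\big).
\]
Insert the potentials of Lemma~\ref{lem:potential}. This proves the claimed bound. It also shows that, for $\delta\le\eta\le\eta'\le R/4$,
\begin{equation}\label{eq:cauchy}
\big\|\Pi_\delta^R\big(B(\eta)/\eta-B(\eta')/\eta'\big)\Pi_\delta^R\big\|\le CR^{-h}\big(\eta'/R+(\delta/R)^{2a}\big).
\end{equation}

Letting $\delta\to0$ shows that $\Pi^RB(\eta)\Pi^R/\eta$ is Cauchy in norm as $\eta\to0$. Call its limit $Y^R$. Next take $\eta=\delta$ in \eqref{eq:cauchy}. For fixed $\eta'$, the operator $\Pi_\delta^RB(\eta')\Pi_\delta^R$ and its adjoint converge strongly as $\delta\to0$. Letting $\eta'\to0$ afterwards proves the last claim.
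\end{proof}

The operators $Y^R$ are consistent in $R$. They define a form $Y^+$ on $\bigcup_R\Pi^R\calH$, whose adjoint we denote by $Y^-$. By \eqref{eq:P},
\begin{equation}\label{eq:Hbound}
\|\mathbf 1_{P\le s}\,Y^\pm\,\mathbf 1_{P\le s}\|\le Cs^h\qquad(s>0).
\end{equation}

\begin{proof}[Proof of the convergence \eqref{eq:main}]
The displacement from $v_j$ to $v_{j+1}$ consists of $p$ horizontal double steps, where $p\in\Z$, and of double rows with angles $\alpha_k$. Set $T_j=T(\delta)^p\prod_kT(\delta e^{i\alpha_k})$. Conjugation by $V_\delta$ gives the exact identity
\[
\delta^{-nh}\big\langle\psi^{\eps_1}(v_1)\cdots\psi^{\eps_n}(v_n)\big\rangle
=\big\langle\Omega,J_\delta^{\eps_1}T_1J_\delta^{\eps_2}\cdots T_{n-1}J_\delta^{\eps_n}\Omega\big\rangle .
\]
There are $O(1/\delta)$ factors in $T_j$, and $\delta(p+\sum_k e^{i\alpha_k})\to z_{j+1}-z_j$. By \eqref{eq:P}, $T_j\Pi_\delta^R$ converges strongly to $e^{i(z_{j+1}-z_j)P}\Pi^R$. Outside the range of $\Pi_\delta^R$, \eqref{eq:energy} gives $E(\delta)\ge c_0\delta/R$. So, for small $\delta$ and all $R$,
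\[
\|T_j(1-\Pi_\delta^R)\|\le e^{-c\im(z_{j+1}-z_j)/R}.
\]

Decompose each $T_j$ along the increasing projections $\Pi_\delta^{2^{-k}}$, $k\ge0$. Between shells $k$ and $l$, $J_\delta^\pm$ has norm at most $C2^{h\max(k,l)}$. On shell $k\ge1$, $T_j$ has norm at most $e^{-c2^k}$. The resulting sum converges uniformly in $\delta$, and each term converges by Proposition~\ref{prop:key}. The limit is
\begin{equation}\label{eq:S}
S_\eps(z)=\big\langle\Omega,Y^{\eps_1}e^{i(z_2-z_1)P}Y^{\eps_2}\cdots e^{i(z_n-z_{n-1})P}Y^{\eps_n}\Omega\big\rangle .
\end{equation}
It is holomorphic and does not depend on the tiling. It is translation invariant, and it is homogeneous of degree $-nh$ because the limit exists along all $\delta\to0$.
\end{proof}

\subsection{Non-triviality and locality}

For $f\in C_c^\infty(\R)$, put
\[
J_\delta^\pm(f)=\delta\sum_jf(j\delta)T(\delta)^jJ_\delta^\pm T(\delta)^{-j},\qquad
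Y^\pm(f)=\int f(x)e^{ixP}Y^\pm e^{-ixP}\,dx .
\]
Decompose into dyadic shells of $P$, and use \eqref{eq:Hbound} and the rapid decay of $\hat f$. This shows that $Y^\pm(f)$ is an operator preserving $\bigcap_k\operatorname{Dom}P^k$, and that it is tempered in $f$. The vacuum expectations of products of these operators are the boundary values of $S_\eps$.

\begin{lemma}\label{lem:tail}
For $u\in\Pi^R\calH$, we have $J_\delta^\pm(f)u\to Y^\pm(f)u$ in $\calH$. Also, $J\Omega\in\calH_+$.
\end{lemma}

\begin{proof}
Let $X$ be a potential and let $R'/R$ be small. Outside the range of $\Pi^{R'}$, we have $E(r)\ge c_0/2$ for some $r=2^{-k}R'$ with $k\ge0$. On the spectral set where this holds for a given $r$, $\lambda(ir)\le1-c$. On the range of $\Pi^R$, $\lambda(ir)\ge1-c/2$.

The block of $X$ between two spectral subspaces of $T(ir)$ on opposite sides of a gap $c/2$ has norm at most $(2/c)\|[T(ir),X]\|\le Cr^a$. Summing over $k$,
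\[
\|(1-\Pi^{R'})X\Pi^R\|\le C(R')^a .
\]
By Lemma~\ref{lem:potential}, $\delta J_\delta$ is a norm limit of operators $T(\delta)XT(\delta)^{-1}-X$. Taking $\delta=1$ proves the second claim. Summation by parts gives
\[
\|(1-\Pi^{R'})J_\delta^\pm(f)\Pi^R\|\le C\|f'\|_1(R')^a
\]
uniformly in $\delta$. Finally, $\Pi^{R'}J_\delta^\pm(f)u$ converges for each $R'$ by Proposition~\ref{prop:key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
By homogeneity, $S_{-+}$ has the stated form with $C\ge0$. If $C=0$, then $Y^R\Omega=0$ for all $R$. Applied to $\Omega$, \eqref{eq:cocycle} reads
\[
(1-U)B(\delta)\Omega=(1-T(\delta))J\Omega.
\]
Project by $\Pi^R$, divide by $\delta$, and let $\delta\to0$. This yields $P\Pi^RJ\Omega=0$. Since $J\Omega\in\calH_+$, the vector $J\Omega$ is carried by the spectral points with $P=0$, where $\lambda\equiv1$. So $UJ\Omega=J\Omega$, and Lemma~\ref{lem:average} forces $J\Omega=0$.

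But $J=\psi_0(1-\bar\rho\,\bar\sigma_0\sigma_2)$ is invertible, because $\rho$ is not an $N$-th root of unity. Hence $C>0$.
\end{proof}

Suppose that the support of $f$ lies strictly to the left of that of $g$. By \eqref{eq:anyon}, $J_\delta^\eps(f)J_\delta^{\eps'}(g)=\omega^{\eps\eps'}J_\delta^{\eps'}(g)J_\delta^\eps(f)$ for small $\delta$. Take matrix elements between vectors in $\Pi^R\calH$ and apply Lemma~\ref{lem:tail} on both sides. We get
\begin{equation}\label{eq:local}
Y^\eps(f)Y^{\eps'}(g)=\omega^{\eps\eps'}Y^{\eps'}(g)Y^\eps(f).
\end{equation}

\subsection{M\"obius covariance}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) and (iii)]
For a large integer $M$, put $k_{ij}=2\eps_i\eps_j/N+2M$ and
\[
F_\eps(z)=S_\eps(z)\prod_{i<j}(z_j-z_i)^{k_{ij}},
\]
with principal branches. Since $e^{i\pi k_{ij}}=\omega^{\eps_i\eps_j}$, \eqref{eq:local} says that the boundary value of $F$ is unchanged by exchanging two adjacent pairs $(z_i,\eps_i)$. The identity extends across the diagonals: the boundary values of $S$ have finite order, and the prefactor vanishes there to high order.

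In the variables $z_{j+1}-z_j$, the boundary value of $F_\eps$ has Fourier transform supported in the positive orthant. Reversing the order of all points shows that it is also supported in the negative orthant. So $F_\eps$ is a polynomial, and the family $F$ is symmetric in the pairs $(z_i,\eps_i)$.

Let $z_2-z_1=iy$ with $y\to0$. By \eqref{eq:Hbound} and \eqref{eq:S}, $S_\eps=O(y^{-2h})$. So $F_\eps$ vanishes on $z_1=z_2$ to order at least $k_{12}-2h$. If $\eps_1\ne\eps_2$, this number is $2M-2$. If $\eps_1=\eps_2$, it exceeds $2M-2$, and the order of vanishing is even by symmetry, hence at least $2M$. This proves (ii).

Now let $z_1=-iy$ with $y\to\infty$. We have $\|e^{-yP}Y^\pm\Omega\|\le Cy^{-h}$, so $S_\eps=O(y^{-h})$. The degree of $F_\eps$ in $z_1$ is therefore at most $d_1+h$, where
\[
d_i=-2h+\sum_{j\ne i}k_{ij}=-2+2M(n-1)+\frac{2\eps_i}N\sum_j\eps_j
\]
is an integer. Since $h<1$, the degree is at most $d_1$. By symmetry, the degree in each $z_i$ is at most $d_i$.

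Such polynomials form a finite-dimensional representation of $\mathfrak{sl}_2$, with generators
\[
\sum_i\partial_i,\qquad\sum_i(z_i\partial_i-d_i/2),\qquad\sum_i(z_i^2\partial_i-d_iz_i).
\]
The first annihilates $F_\eps$ by translation invariance. So does the second, because $F_\eps$ is homogeneous of degree $\frac12\sum d_i$. In a finite-dimensional representation, an extremal vector of weight zero is invariant. Thus $F_\eps$ is M\"obius covariant with weights $-d_i/2$. Dividing by the prefactor gives (iii).
\end{proof}

\subsection{Proof of Corollary~\ref{cor:spin}}

By \eqref{eq:bound}, a two-point function of parafermions is bounded by a sum of four spin correlations. Moving a spin by a bounded distance changes such a correlation by a bounded factor, as one sees by modifying the character expansion along a fixed path. The lower bound now follows from \eqref{eq:main}, Theorem~\ref{thm:main}(i) and the symmetries of the square lattice.

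Let $m=\langle\sigma_0^k\rangle$, which is real. Wiring two large disjoint boxes and applying Ginibre's inequality gives
\begin{equation}\label{eq:mix}
\limsup_{|x|\to\infty}\,\langle\sigma_0^k\bar\sigma_x^k\rangle\le m^2 .
\end{equation}
Choose smooth non-negative functions $f,\chi,g$ of integral $1$, with disjoint compact supports lying in this order from left to right. Put
\[
A_\delta=\delta\sum_j\chi(j\delta)T(\delta)^j\Sigma^kT(\delta)^{-j}.
\]
These operators are uniformly bounded. By \eqref{eq:mix}, $A_\delta\Omega$ and $A_\delta^*\Omega$ both tend to $m\Omega$.

For small $\delta$, $A_\delta J_\delta^+(g)=\omega^kJ_\delta^+(g)A_\delta$. So, for $u\in\Pi^R\calH$, Lemma~\ref{lem:tail} gives
\[
\langle u,A_\delta J_\delta^+(g)\Omega\rangle=\omega^k\langle J_\delta^-(g)u,A_\delta\Omega\rangle\longrightarrow\omega^km\,\langle u,Y^+(g)\Omega\rangle .
\]
By density, this holds for all $u\in\calH_+$. Since $J_\delta^+(f)\Omega\to Y^+(f)\Omega$, we get
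\[
\langle J_\delta^+(f)\Omega,A_\delta J_\delta^+(g)\Omega\rangle\longrightarrow\omega^km\,\langle Y^+(f)\Omega,Y^+(g)\Omega\rangle .
\]
On the other hand, $A_\delta^*$ commutes with $J_\delta^+(f)$. The same argument applied to the left-hand vector gives the same limit without the factor $\omega^k$. The inner product is non-zero by Theorem~\ref{thm:main}(i). So $m=0$ whenever $\omega^k\ne1$, and \eqref{eq:mix} shows that the two-point function tends to $0$. \qed

\begin{thebibliography}{99}\small
\bibitem{Araki} H. Araki. Gibbs states of a one dimensional quantum lattice. \emph{Comm. Math. Phys.} 14, 1969.
\bibitem{ADHLM1} E. Averous, H. Duminil-Copin, T. He, P. Lammers, I. Manolescu. Conformal invariance of the six-vertex model's height function. arXiv:2610.07454.
\bibitem{ADHLM2} E. Averous, H. Duminil-Copin, T. He, P. Lammers, I. Manolescu. Conformal invariance of the planar four-state Potts model and its random-cluster representation. arXiv:2610.08507.
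\bibitem{Baxter} R. J. Baxter. Solvable eight-vertex model on an arbitrary planar lattice. \emph{Philos. Trans. Roy. Soc. A} 289, 1978.
\bibitem{Borchers} H.-J. Borchers. The CPT-theorem in two-dimensional theories of local observables. \emph{Comm. Math. Phys.} 143, 1992.
\bibitem{Cardy} J. Cardy. Discrete holomorphicity at two-dimensional critical points. \emph{J. Stat. Phys.} 137, 2009.
\bibitem{CS} D. Chelkak, S. Smirnov. Universality in the 2D Ising model and conformal invariance of fermionic observables. \emph{Invent. Math.} 189, 2012.
\bibitem{DKKMO} H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu, M. Oulamara. Rotational invariance in critical planar lattice models. arXiv:2012.11672.
\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers, I. Manolescu. Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. arXiv:2603.06268.
\bibitem{FZ} V. A. Fateev, A. B. Zamolodchikov. Self-dual solutions of the star-triangle relations in $Z_N$-models. \emph{Phys. Lett. A} 92, 1982.
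\bibitem{Frohlich} J. Fr\"ohlich. Unbounded, symmetric semigroups on a separable Hilbert space are essentially selfadjoint. \emph{Adv. in Appl. Math.} 1, 1980.
\bibitem{Ginibre} J. Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.} 16, 1970.
\bibitem{HM} U. T. Hansen, I. Manolescu. Universality of large-scale geometry for critical random-cluster models. arXiv:2611.00425.
\bibitem{KL} A. Klein, L. J. Landau. Construction of a unique self-adjoint generator for a symmetric local semigroup. \emph{J. Funct. Anal.} 44, 1981.
\bibitem{OA1} OpenAI. Conformal limits of critical square-lattice random-cluster interfaces. Preprint, github.com/openai/math, 2026.
\bibitem{OA2} OpenAI. The joint scaling limit of critical Ashkin--Teller currents. Preprint, github.com/openai/math, 2026.
\bibitem{Qiu} Z. Qiu. Universal rotational invariance of two-point functions in cubic lattice models: Ising, Potts and $O(N)$. arXiv:2611.35889.
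\bibitem{RC} M. A. Rajabpour, J. Cardy. Discretely holomorphic parafermions in lattice $Z_N$ models. \emph{J. Phys. A} 40, 2007.
\bibitem{Smirnov} S. Smirnov. Conformal invariance in random cluster models. I. Holomorphic fermions in the Ising model. \emph{Ann. of Math.} 172, 2010.
\bibitem{Thacker} H. B. Thacker. Corner transfer matrices and Lorentz invariance on a lattice. \emph{Physica D} 18, 1986.
\bibitem{ZF} A. B. Zamolodchikov, V. A. Fateev. Nonlocal (parafermion) currents in two-dimensional conformal quantum field theory and self-dual critical points in $Z_N$-symmetric statistical systems. \emph{Sov. Phys. JETP} 62, 1985.
\end{thebibliography}
\end{document}
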